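# Lascar strong types and hyperimaginaries in simple theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Hausdorff group is the Lascar group of a simple first-order theory. In particular, there is a countable simple theory in which Lascar strong types differ from strong types, so simple theories need not eliminate hyperimaginaries. Two variants of the construction give a simple theory in which forking differs from thorn-forking, and a definable group $V$ in a simple theory with $V^{00}\neq V^0$.

## 1. Introduction

In a simple theory, the independence theorem holds for Lascar strong types [KP], and canonical bases are hyperimaginaries [HKP]. It has been open since the late 1990s whether these notions are needed. Is every strong type a Lascar strong type (Lstp = stp)? More generally, does every simple theory eliminate hyperimaginaries?

The best previous results are the following.

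- Stable theories [PP] and supersimple theories [BPW] eliminate hyperimaginaries.
- Lstp = stp holds in small simple theories [K] and in low theories [B, S].
- Small CM-trivial simple theories eliminate hyperimaginaries [PW]. That paper notes that the question is open even for one-based simple theories.
- Outside simplicity, elimination can fail without the strict order property [CW]. Every compact group is the Lascar group of some theory (Bouscaren, Lascar and Pillay; see [Z]).
- Forking equals thorn-forking in simple theories that eliminate hyperimaginaries [EO].
- Type-definable groups in supersimple theories are intersections of definable groups [W]. No group with $G^{00}_A\ne G^0_A$ was known in a simple theory [P].

Freitag and Mutchnik [FM] recently refuted the related stable forking conjecture. Their example is supersimple, so it eliminates hyperimaginaries.

Dobrowolski, Kim and Lee [DKL] proposed approaching Lstp = stp through the first homology group $H_1(p)$ of a strong type. They asked whether $H_1(p)$ always vanishes in a simple theory [DKL, Question 4.9].

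We answer these questions negatively.

**Theorem A.** *For every compact Hausdorff group $G$ there is a complete one-based simple theory $T_G$ with $\operatorname{Gal}_L(T_G)\cong G$ as topological groups. It is countable if $G$ is metrizable. If $G$ is connected and nontrivial, then no strong $1$-type over $\emptyset$ is a Lascar strong type, and $T_G$ does not eliminate hyperimaginaries.*

**Corollary.** *The groups $H_1(p)$, for $p$ the strong type of a model of a simple theory, are exactly the compact connected abelian groups.*

**Theorem B.** *There is a countable simple theory in which forking and thorn-forking differ, even over models. It has a hyperimaginary that is not interbounded with any sequence of imaginaries.*

**Theorem C.** *There is a countable simple theory whose monster model $V$ expands a $\mathbb Q$-vector space, such that for every small set $A$ we have $V^0_A=V$ and $V/V^{00}_A\cong\widehat{\mathbb Q}$, the Pontryagin dual of the discrete group $\mathbb Q$. The type-definable subgroup $V^{00}_A$ is not an intersection of definable subgroups.*

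**The idea.** Give each point a position in $G$, and colour each pair of points by finite-valued approximations to their relative position. If the colours may be chosen freely among the accurate ones, independent amalgamation is easy. The obstacle is quantifier elimination. The existence of a point with prescribed colours is a closed condition on the parameters, and it need not be open.

We therefore let each point $y$ have special neighbours $f_0(y),f_1(y),\dots$, towards which its colours may be slightly inaccurate. The tolerance tends to zero with the index, and each inaccuracy is controlled by conditions on finitely many other colours. A new point can treat all the parameters of a formula as special neighbours, and this makes solvability an open condition (Lemma 3.2). Special neighbours lie in the definable closure, so they do not obstruct independent amalgamation.

The use of a $G$-torsor follows [Z]. Bounded sets of special neighbours, with no uniform bound, occur in Casanovas's non-low simple theory [C]. The closure in Section 6 is in the spirit of Hrushovski's constructions and of the confined configurations of free projective planes [HP].

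## 2. Two standard tools

We write $\mathfrak C$ for a monster model. The empty structure is allowed in languages without constants.

**Lemma 2.1.** *Let $\mathcal K$ be a nonempty elementary class, closed under unions of chains, with the following property.*

> **(O)** *Suppose $A\subseteq B$ are in $\mathcal K$, $\bar a\in A$, $\varphi$ is quantifier-free and $B\models\exists\bar y\,\varphi(\bar a,\bar y)$. Then there is an existential formula $\theta$ with $A\models\theta(\bar a)$ such that, whenever $A'\in\mathcal K$ and $A'\models\theta(\bar a')$, some extension of $A'$ in $\mathcal K$ satisfies $\exists\bar y\,\varphi(\bar a',\bar y)$.*

*Let $T$ be the complete theory of an existentially closed member of $\mathcal K$, and let $\mathfrak C\models T$. Then:*

1. *If $A\subseteq B$ are small members of $\mathcal K$ and $A$ is a substructure of $\mathfrak C$, then $B$ embeds in $\mathfrak C$ over $A$.*
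2. *Every isomorphism between small substructures of $\mathfrak C$ that belong to $\mathcal K$ is elementary.*

*Proof.* For each pair $\theta,\varphi$ as in (O), the sentence $\forall\bar x(\theta\to\exists\bar y\,\varphi)$ belongs to $T$. Existential formulas pass from $A$ up to $\mathfrak C$. So the diagram of $B$ over $A$ is finitely satisfiable in $\mathfrak C$, which gives (1). Small elementary substructures of $\mathfrak C$ belong to $\mathcal K$. Hence, by (1), the isomorphisms in (2) form a back-and-forth system. ∎

**Fact 2.2** (Kim–Pillay [KP]). *Let $\downarrow$ be an automorphism-invariant ternary relation on small subsets of $\mathfrak C$ with the following properties.*

- *Symmetry and finite character.*
- *Transitivity: for $Z\subseteq Y\subseteq Y'$, $X\downarrow_ZY'$ if and only if $X\downarrow_ZY$ and $X\downarrow_YY'$.*
- *Local character: for finite $X$ and any $Y$, there is $Z\subseteq Y$ with $|Z|\le|T|$ and $X\downarrow_ZY$.*
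- *Extension: for all $X,Y,Z$, there is $X'\equiv_ZX$ with $X'\downarrow_ZY$.*
- *The independence theorem: if $M$ is a model, $a_1\equiv_Ma_2$, $a_i\downarrow_MB_i$ and $B_1\downarrow_MB_2$, then there is $a\downarrow_MB_1B_2$ with $a\equiv_{MB_i}a_i$ for $i=1,2$.*

*Then $T$ is simple and $\downarrow$ is forking independence.*

Throughout the paper, $\eta_j=2^{-j-1}$ for $j<\omega$.

## 3. The theory $T_G$

Let $G$ be a compact Hausdorff group. Fix a family $(d_\lambda)_{\lambda\in\Lambda}$ of continuous pseudometrics on $G$, with $d_\lambda(g^{-1},h^{-1})=d_\lambda(g,h)$, such that

$$\text{every neighbourhood of the diagonal in }G^2\text{ contains some set }\{d_\lambda\le4\}.\tag{3.1}$$

The family of all such pseudometrics works. If $G$ is metrizable, take $\Lambda=\omega$ and $d_n=2^nd$, where $d$ is a compatible inversion-invariant metric.

Choose finite sets $D_\lambda=D_\lambda^{-1}\subseteq G$ containing $1$, such that every element of $G$ is at $d_\lambda$-distance at most $1$ from $D_\lambda$. By uniform continuity of multiplication, choose for each $\lambda$ and $j$ an index $\mu=\mu(\lambda,j)$ such that

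$$d_\mu(u,u')\le2\ \text{ and }\ d_\mu(v,v')\le2\quad\Longrightarrow\quad d_\lambda(uv,u'v')\le\eta_j.\tag{3.2}$$

The language has unary function symbols $f_j$ ($j<\omega$) and binary relation symbols $R_{\lambda,g}$ ($\lambda\in\Lambda$, $g\in D_\lambda$). If $f_j(y)=x\neq y$, we say there is an *arrow* $y\xrightarrow{j}x$ with *label* $j$. A *cocycle* on a set $A$ is a map $\delta:A^2\to G$ with $\delta(x,y)\delta(y,z)=\delta(x,z)$.

Let $\mathcal K_G$ be the class of structures $A$ satisfying the following conditions.

**(A1)** There is no directed cycle of arrows, and any two points are joined by at most one arrow.

**(A2)** For each $\lambda$, the relations $R_{\lambda,g}$ partition $A^2$. We write $c_\lambda(x,y)=g$ for $R_{\lambda,g}(x,y)$, and call this value a *colour*. We require $c_\lambda(x,x)=1$ and $c_\lambda(y,x)=c_\lambda(x,y)^{-1}$.

**(A3)** There is a cocycle $\delta$ on $A$ whose *errors* $e_\lambda(x,y)=d_\lambda(c_\lambda(x,y),\delta(x,y))$ satisfy, for all $\lambda$,
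$$e_\lambda(x,y)\le\begin{cases}1+2\eta_j&\text{if $x,y$ are joined by an arrow with label $j$,}\\ 1&\text{if $x,y$ are not joined by an arrow.}\end{cases}$$

**(A4)** If $y\xrightarrow{i}x$ and $y\xrightarrow{j}z$ with $i<j$, then for every $\lambda$, with $\mu=\mu(\lambda,j)$, the following holds:
$$\Delta_{\lambda,j}(y,x,z):\qquad d_\lambda\big(c_\lambda(y,z),\ c_\mu(y,x)\,c_\mu(x,z)\big)\le1+\eta_j.$$

All errors are at most $2$. So by (3.1), $\delta$ is unique, and $\delta(x,y)$ is a continuous function of the colours of $(x,y)$. Call a colour *accurate* if its error is at most $1$. Accurate colours can be chosen for any value of $\delta$.

The condition $\Delta_{\lambda,j}$ mentions only three colours. By (3.2) and the cocycle identity, whenever $e_\mu(y,x)\le 2$ and $e_\mu(x,z)\le2$ we have

$$e_\lambda(y,z)\le1\quad\Longrightarrow\quad\Delta_{\lambda,j}(y,x,z)\quad\Longrightarrow\quad e_\lambda(y,z)\le1+2\eta_j.\tag{3.3}$$

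The class $\mathcal K_G$ is closed under substructures. It is also closed under ultraproducts. Indeed, (A1), (A2) and (A4) are first-order. For (A3), take the ultralimit of the cocycles and use the equivalent formulation: for every $j$, if $e_\lambda(x,y)>1+2\eta_j$, then $x,y$ are joined by an arrow with label less than $j$. Thus $\mathcal K_G$ is a universal elementary class.

**Lemma 3.1 (gluing).** *Let $(A_s)$ be members of $\mathcal K_G$, any two of which intersect in a common substructure. Let $\delta$ be a cocycle on $\bigcup_sA_s$ extending their cocycles. Then $\bigcup_sA_s$ carries a structure in $\mathcal K_G$, with cocycle $\delta$, that extends every $A_s$.*

*Proof.* The functions are already defined. Colour the remaining pairs accurately, respecting (A2). A directed cycle, or a triple as in (A4), would lie in a single $A_s$, because each $A_s$ is closed under the functions. ∎

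The next lemma is the main step.

**Lemma 3.2.** *Let $B\in\mathcal K_G$, let $Z\subseteq B$ be finite, and let $y\in B\setminus Z$ receive no arrow from $Z$. Let $N<\omega$, and let $\Gamma\subseteq\Lambda$ be finite. Then there is a finite $\Gamma'\supseteq\Gamma$ with the following property.*

*Suppose $A'\in\mathcal K_G$ and $z\mapsto z'$ is an injection $Z\to A'$ preserving $c_\lambda$ for $\lambda\in\Gamma'$. Then $A'$ has an extension $A'\sqcup\{y'\}\in\mathcal K_G$ such that:*

- *$c_\lambda(y',z')=c_\lambda(y,z)$ for $z\in Z$ and $\lambda\in\Gamma$;*
- *$y'\xrightarrow{j}z'$ whenever $z\in Z$ and $y\xrightarrow{j}z$;*
- *all other arrows from $y'$ have labels greater than $N$.*

*Proof.* If $Z$ is empty, use Lemma 3.1. Otherwise, enumerate $Z$ as $z_1,\dots,z_k$ and assign labels $j_1<\dots<j_k$ as follows. First list the points that receive an arrow from $y$, with the labels of those arrows. Then list the other points, with new labels greater than $N$.

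The points with new labels are not joined to $y$, so their colours with $y$ are accurate. By (A3), (A4) and the first implication of (3.3), the following hold in $B$ for all $\lambda$:

$$e_\lambda(y,z_1)\le1+2\eta_{j_1},\qquad\Delta_{\lambda,j_l}(y,z_m,z_l)\quad(m<l).\tag{3.4}$$

Define finite sets $\Gamma_k\subseteq\dots\subseteq\Gamma_1$ by

$$\Gamma_k=\Gamma,\qquad\Gamma_{l-1}=\Gamma_l\cup\{\mu(\lambda,j_l):\lambda\in\Gamma_l\},\tag{3.5}$$

and put $\Gamma'=\Gamma_1$.

Given $A'$ and the injection, add a point $y'$ whose only arrows are $y'\xrightarrow{j_l}z_l'$ for $1\le l\le k$. Extend the cocycle of $A'$ by
$$\delta(y',a)=\delta^B(y,z_1)\,\delta^{A'}(z_1',a)\qquad(a\in A').$$
For $\lambda\in\Gamma_l$, put $c_\lambda(y',z_l')=c_\lambda(y,z_l)$, and call these colours *copied*. Choose all other colours $c_\lambda(y',a)$ accurately, and complete the colouring using (A2). Condition (A1) is clear. We check the other conditions in three steps.

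*Copied colours satisfy (A4).* Let $m<l$ and $\lambda\in\Gamma_l$. Then $\mu(\lambda,j_l)\in\Gamma_m\subseteq\Gamma'$. So the three colours in $\Delta_{\lambda,j_l}(y',z_m',z_l')$ equal the corresponding colours in $B$, and (3.4) applies.

*All colours satisfy (A3).* Only copied colours need checking. For $l=1$, use (3.4) and $\delta(y',z_1')=\delta(y,z_1)$. In particular, all errors on $(y',z_1')$ are at most $2$. For $l>1$, apply the second implication of (3.3) to $\Delta_{\lambda,j_l}(y',z_1',z_l')$.

*The remaining colours satisfy (A4).* They are accurate, and we now know that all errors are at most $2$. So the first implication of (3.3) applies. ∎

**Proposition 3.3.** *$\mathcal K_G$ satisfies (O).*

*Proof.* Let $A\subseteq B$ and $B\models\varphi(\bar a,\bar b)$. Let $W$ be the finite set consisting of $\bar a$, $\bar b$ and the values of all subterms of $\varphi$. Put $X=W\cap A$. Let $N$ bound the indices of the function symbols in $\varphi$, and let $\Gamma$ be the set of colour indices in $\varphi$.

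No arrow leaves $A$, and there are no directed cycles. So we can enumerate $W\setminus A$ as $y_1,\dots,y_r$ so that $y_s$ receives no arrow from $Z_s=X\cup\{y_1,\dots,y_{s-1}\}$. Put $\Gamma^r=\Gamma$. For $s=r,\dots,1$, let $\Gamma^{s-1}$ be the set that Lemma 3.2 gives for $Z_s,y_s,N,\Gamma^s$.

Let $\theta(\bar x)$ say that there is an injection of $X$, sending $\bar a$ to $\bar x$, that preserves the colours indexed by $\Gamma^0$ and all true equations $f_i(u)=v$ with $i\le N$ and $u,v\in X$. This is an existential formula true of $\bar a$ in $A$.

If $A'\models\theta(\bar a')$, apply Lemma 3.2 for $s=1,\dots,r$. We obtain an injection of $W$ into an extension of $A'$. It preserves the colours indexed by $\Gamma$ and all true equations $f_i(u)=v$ with $i\le N$ and $u,v\in W$. Hence it preserves the values of the subterms of $\varphi$, and therefore the truth of $\varphi$. ∎

Let $T_G$ be the theory of an existentially closed member of $\mathcal K_G$. Every substructure of $\mathfrak C$ lies in $\mathcal K_G$, so $T_G$ eliminates quantifiers by Lemma 2.1(2).

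## 4. Proof of Theorem A

Write $\langle X\rangle$ for the substructure generated by $X$, and call $X$ *closed* if $X=\langle X\rangle$. Since the functions are unary, $\langle X\rangle=\bigcup_{x\in X}\langle x\rangle$.

Fix a map $\pi:\mathfrak C\to G$ with $\delta(x,y)=\pi(x)^{-1}\pi(y)$, and call $\pi(x)$ the *position* of $x$. An isomorphism between closed sets preserves $\delta$. It therefore preserves positions if it fixes a point.

To *glue and embed over $D$* means to apply Lemma 3.1 and then Lemma 2.1(1) over a closed set $D$. We specify the cocycle by assigning positions to the new points. If $D\neq\emptyset$, the embedded points have exactly these positions.

**Proposition 4.1.** *$T_G$ is simple, and its forking independence is*
$$X\downarrow_ZY\iff\langle X\rangle\cap\langle Y\rangle\subseteq\langle Z\rangle.$$

*Proof.* We use Fact 2.2. Invariance, symmetry, finite character and transitivity are immediate. Local character holds because finitely generated substructures are countable.

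For extension, let $C\subseteq A,B$ be closed. Take an abstract copy of $A$ over $C$ that meets $B$ only in $C$, with the same positions as $A$. Glue and embed over $B$. By quantifier elimination, the image has the same type as $A$ over $C$.

For the independence theorem, pass to generated substructures. We have closed sets $A_1,A_2,B_1,B_2$ containing a model $M$, with
$$A_1\cap B_1=A_2\cap B_2=B_1\cap B_2=M,$$
and an isomorphism $A_1\to A_2$ over $M$. This isomorphism preserves positions.

Take an abstract copy $A$ of $A_1$ over $M$, with the same positions, meeting $B_1\cup B_2$ only in $M$. Give $A\cup B_i$ the structure of $A_i\cup B_i$. The three structures $A\cup B_1$, $A\cup B_2$ and $B_1\cup B_2$ satisfy the hypotheses of Lemma 3.1. Glue and embed over $B_1\cup B_2$. By quantifier elimination, the image of $A$ is as required. ∎

In particular, $\bar a\downarrow_{\langle\bar a\rangle\cap M}M$ for every tuple $\bar a$ and model $M$. So $T_G$ is one-based.

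Recall that $\operatorname{Gal}_L=\operatorname{Aut}(\mathfrak C)/\operatorname{Autf}(\mathfrak C)$, where $\operatorname{Autf}(\mathfrak C)$ is generated by the automorphisms that fix a small model pointwise. For a small model $M$, it carries the quotient topology from the compact space of types $\operatorname{tp}(\sigma M/M)$, $\sigma\in\operatorname{Aut}(\mathfrak C)$ [Z].

Every automorphism $\sigma$ preserves $\delta$. So there is a unique $\rho(\sigma)\in G$ with $\pi(\sigma x)=\rho(\sigma)\pi(x)$ for all $x$, and $\rho$ is a homomorphism.

**Proposition 4.2.** *$\rho$ induces an isomorphism of topological groups $\operatorname{Gal}_L(T_G)\to G$.*

*Proof.* Fix a small model $M$.

*Surjectivity.* Given $g\in G$, take a disjoint copy $M'$ of $M$ with positions $\pi(x')=g\pi(x)$. Glue and embed over $M$. The map $x\mapsto x'$ extends to an automorphism $\sigma$, and $\rho(\sigma)=g$.

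*Kernel.* An automorphism that fixes a point lies in $\ker\rho$. So $\operatorname{Autf}(\mathfrak C)\subseteq\ker\rho$.

For the converse, first let $h:M_1\to M_2$ be a position-preserving isomorphism between disjoint small models. By extension, choose a small model $N_0$ disjoint from $M_1$. Take a new abstract copy $N$ of $N_0$, with the same positions. Using $h$, give both $N\cup M_1$ and $N\cup M_2$ the structure of $N_0\cup M_1$. Glue these with $M_1\cup M_2$ and embed over $M_1\cup M_2$. By quantifier elimination, $N$ is an elementary submodel and $h\cup\mathrm{id}_N$ is elementary. So $h$ extends to an element of $\operatorname{Autf}(\mathfrak C)$.

Now suppose $\rho(\sigma)=1$. Glue and embed to obtain a copy $M^*$ of $M$, with the same positions, disjoint from $M\cup\sigma M$. Apply the previous paragraph to $M\to M^*$ and to $M^*\to\sigma M$. This gives $\tau\in\operatorname{Autf}(\mathfrak C)$ that agrees with $\sigma$ on $M$. Then $\tau^{-1}\sigma$ fixes $M$, so $\sigma\in\operatorname{Autf}(\mathfrak C)$.

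*Topology.* For $a\in M$ we have $\rho(\sigma)=\pi(a)\delta(a,\sigma a)\pi(a)^{-1}$. This depends continuously on $\operatorname{tp}(\sigma M/M)$. The induced map is thus a continuous bijection from a quasi-compact space to a Hausdorff space, hence a homeomorphism. ∎

Now let $G$ be connected and nontrivial. For $e\in\operatorname{acl}^{eq}(\emptyset)$, the element $\sigma(e)$ is a locally constant function of $\operatorname{tp}(\sigma M/M)$, and it depends only on the class of $\sigma$ in $\operatorname{Gal}_L$. By connectedness it is constant. Thus $\operatorname{acl}^{eq}(\emptyset)=\operatorname{dcl}^{eq}(\emptyset)$, and every complete type over $\emptyset$ is a strong type.

Let $a\in\mathfrak C$, and choose $\sigma$ with $\rho(\sigma)\neq1$. Then $a$ and $\sigma a$ have the same strong type. They have different positions, so their Lascar strong types differ.

The equivalence relation $\delta(x,y)=1$ is type-definable and bounded, and it has more than one class on $p=\operatorname{tp}(a)$. Any $\emptyset$-definable equivalence relation that is coarser on $p$ has finitely many classes on $p$. It then has only one, since $p$ is a strong type. So $\delta(x,y)=1$ is not an intersection of $\emptyset$-definable equivalence relations on $p$, and $T_G$ does not eliminate hyperimaginaries. This proves Theorem A. ∎

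*Proof of the Corollary.* Let $p$ be the strong type of a model. By [DKL, Remark 4.6], $H_1(p)$ is the abelianization of the Lascar group over $\operatorname{acl}^{eq}(\emptyset)$. In a simple theory this is a compact connected abelian group [DKKL, Section 1]. Conversely, if $G$ is such a group, then $H_1(p)\cong G$ in $T_G$. ∎

## 5. Proof of Theorem B

We repeat the construction with positions on many disjoint real lines.

### The theory

Let $\overline{\mathbb R}=\mathbb R\cup\{\infty\}$ be the one-point compactification, with $-\infty=\infty$. Addition extends continuously to $\mathbb R\times\overline{\mathbb R}$. Identify $\overline{\mathbb R}$ with a circle, with arc-length metric $d$, so that $r\mapsto-r$ is an isometry. Put $\Lambda=\omega$ and $d_n=2^nd$.

Choose finite sets $D_n=-D_n\subseteq\mathbb R$ containing $0$, such that every point of $\overline{\mathbb R}$ is within $d_n$-distance $1$ of $D_n$. Arrange that no point of $D_n$ is at $d_n$-distance exactly $1$ from $\infty$.

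The sets $K_j=\{r:d_j(r,\infty)\ge1\}$ are increasing compact subsets of $\mathbb R$. By uniform continuity, choose $\mu(n,j)$ so that (3.2), written additively, holds for $u\in K_j$, $v\in\overline{\mathbb R}$ and $u',v'\in\mathbb R$.

A *cocycle* is now a map $\delta:A^2\to\overline{\mathbb R}$ such that $\delta(x,x)=0$, $\delta(y,x)=-\delta(x,y)$, and
$$\delta(x,z)=\delta(x,y)+\delta(y,z)\quad\text{whenever }\delta(x,y)\ne\infty.$$
Equivalently, $A$ is partitioned into *galaxies*, $\delta$ is a real-valued cocycle on each galaxy, and $\delta=\infty$ between galaxies. Ultralimits of cocycles are cocycles. The implications (3.3) hold provided that $\delta(y,x)\in K_j$.

Define $\mathcal K_{\mathbb R}$ by (A1)–(A4), written additively, together with:

**(A5)** If $y\xrightarrow{j}x$, then $d_j(c_j(y,x),\infty)\ge3$.

Errors are at most $2$, so this inequality implies $\delta(y,x)\in K_j$. In particular, arrows stay inside galaxies. As before, $\mathcal K_{\mathbb R}$ is a universal elementary class and Lemma 3.1 holds.

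**Lemma 5.1.** *Lemma 3.2 holds for $\mathcal K_{\mathbb R}$.*

*Proof.* Let $Z_0$ be the part of $Z$ in the galaxy of $y$. The colours between $y$ and $Z\setminus Z_0$ are accurate. If $Z_0$ is empty, put $y'$ in a new galaxy with no arrows, copy these colours, and choose the others accurately.

Otherwise, follow the proof of Lemma 3.2 with $Z_0=\{z_1,\dots,z_k\}$ in place of $Z$. Choose the new labels so large that $d_{j_l}(c_{j_l}(y,z_l),\infty)\ge3$. This is possible because $\delta(y,z_l)\neq\infty$. Then $\delta(y,z_m)\in K_{j_m}$ for all $m$, so (3.4) holds.

Add $j_1,\dots,j_k$ to $\Gamma$ before forming (3.5). The new arrows then satisfy (A5). The verification of (A3) uses (3.3) only with $\delta(y',z_1')=\delta(y,z_1)\in K_{j_1}$, so it remains valid. Next, (A3) and (A5) give $\delta(y',z_m')\in K_{j_m}$ for all $m$. This justifies the use of (3.3) in the last step.

It remains to copy $c_n(y,z)$ for $z\in Z\setminus Z_0$ and $n\in\Gamma$. By accuracy and the choice of $D_n$, we have $d_n(c_n(y,z),\infty)<1$. Since $\delta(z_1,z)=\infty$, an injection that preserves $c_s$ has $d_s(\delta(z_1',z'),\infty)\le4$. For $s$ large enough, independently of $A'$, the value
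$$\delta(y',z')=\delta(y,z_1)+\delta(z_1',z')$$
is then so close to $\infty$ that $c_n(y,z)$ is an accurate colour for $(y',z')$. Add such an $s$ to $\Gamma'$, and use these accurate colours. ∎

The proof of Proposition 3.3 now applies unchanged. Lemma 2.1 gives a countable theory $T_{\mathbb R}$ with quantifier elimination.

**Proposition 5.2.** *$T_{\mathbb R}$ is simple. We have $X\downarrow_ZY$ if and only if $\langle X\rangle\cap\langle Y\rangle\subseteq\langle Z\rangle$ and every galaxy meeting both $X$ and $Y$ meets $Z$.*

*Proof.* The sets $X$ and $\langle X\rangle$ meet the same galaxies. So, as before, only extension and the independence theorem need proof.

Suppose some structures pairwise intersect in a common substructure $C$. Their union has a unique cocycle that extends the given ones and in which every galaxy meeting two of the structures meets $C$. Use this cocycle in the proof of Proposition 4.1. In the independence theorem, apply this to $A,B_1,B_2$. By uniqueness, the cocycle restricts to the prescribed ones on $A\cup B_1$, $A\cup B_2$ and $B_1\cup B_2$. So Lemma 3.1 applies, and $A$ is independent from $B_1\cup B_2$ over $M$ in the result. ∎

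If $x\in\operatorname{acl}(Z)$ then $x\downarrow_Zx$. Hence $\operatorname{acl}(Z)=\langle Z\rangle$ in the home sort.

### Imaginaries

**Lemma 5.3.** *Every imaginary $e$ is algebraic over $C=\operatorname{acl}^{eq}(e)\cap\mathfrak C$.*

*Proof.* Write $e=F(\bar a)$ with $F$ definable over $\emptyset$, and let $A=\langle C\bar a\rangle$, viewed as a tuple. A *copy* is a realization $A'$ of $\operatorname{tp}(A/C)$. We write $x'$ for its element corresponding to $x\in A$, and $F(A')$ for $F(\bar a')$. No element of $A\setminus C$ is algebraic over $Ce$. By Neumann's lemma and compactness, there is a copy $B$ with $A\cap B=C$ and $F(B)=e$.

Let $A_\infty$ be the set of points of $A$ whose galaxies miss $C$. For $t\in\mathbb R$, call a copy $A''$ a *$t$-shift* of a copy $A'$ if $A'\cap A''=C$ and $\delta(x',x'')=t$ for all $x\in A_\infty$. For $x\notin A_\infty$, we have $\delta(x',x'')=0$ automatically. By gluing and embedding, every copy has a $t$-shift that is disjoint, outside $C$, from any prescribed small set.

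Suppose $A'$ is a $0$-shift of $A$. Take a new abstract copy $B^*$ of $B$ over $C$, and give both $A\cup B^*$ and $A'\cup B^*$ the structure of $A\cup B$. Pull back the cocycle along the natural map $A\cup A'\cup B^*\to A\cup B$. Since $A'$ is a $0$-shift, this extends the cocycle of $A\cup A'$. Glue and embed over $A\cup A'$. By quantifier elimination,
$$F(A)=F(B^*)=F(A').$$

So $0$-shifts preserve $F$. By compactness and the continuity of $\delta$, there is $\epsilon>0$ such that all $t$-shifts with $|t|<\epsilon$ preserve $F$. Composing small shifts, we find for every $t$ a $t$-shift $A'$ of $A$ with $F(A')=e$.

For $x,y\in A_\infty$, such a shift has $\delta(x,y')=\delta(x,y)+t$. Let $t\to\infty$. Compactness gives a copy $A'$ with $F(A')=e$, $A\cap A'=C$, and $\delta(x,y')=\infty$ for all $x,y\in A_\infty$. Then $A\downarrow_CA'$ by Proposition 5.2. Since $e$ is definable over each of $A$ and $A'$, it is algebraic over $C$. ∎

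For $X\subseteq\mathfrak C^{eq}$, put $\widehat X=\operatorname{acl}^{eq}(X)\cap\mathfrak C$. By Lemma 5.3, $X$ and $\widehat X$ are interalgebraic, and $\widehat X=\bigcup_{x\in X}\widehat{\{x\}}$. Define
$$X\downarrow^a_ZY\iff\widehat X\cap\widehat Y\subseteq\widehat Z.$$

This relation is invariant, symmetric and transitive in the sense of Fact 2.2. It has finite character, and is unchanged when $Z$ is added to either side. It is implied by forking independence, so it has local character and extension. Also, $x\downarrow^a_Zx$ implies $x\in\operatorname{acl}^{eq}(Z)$. Thus it is a strict independence relation on $\mathfrak C^{eq}$ in Adler's sense. By [A], every such relation implies thorn-independence.

Let $C$ be any small closed set, for example $\emptyset$ or a model. Glue and embed two distinct points $a,b$ with no outgoing arrows, in a galaxy missing $C$, with $\delta(a,b)=0$. Then $a\downarrow^a_Cb$, so $a$ and $b$ are thorn-independent over $C$. By Proposition 5.2, $\operatorname{tp}(a/Cb)$ forks over $C$.

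Finally, take $C=\emptyset$, and let $h$ be the common class of $a$ and $b$ under the type-definable equivalence relation $\delta(x,y)=0$. An imaginary bounded over $h$ is algebraic over each of $a$ and $b$. By Lemma 5.3 it lies in $\operatorname{acl}^{eq}(\emptyset)$. But $h$ is not bounded over $\emptyset$, because independent conjugates of $a$ lie in different galaxies. So $h$ is not interbounded with any sequence of imaginaries. This proves Theorem B. ∎

## 6. Proof of Theorem C

Let $S=\widehat{\mathbb Q}$. This is a compact metrizable group and a $\mathbb Q$-vector space, and each scalar acts continuously. Fix a compatible metric $d$ and put $d_n=2^nd$. Choose finite sets $D_n\subseteq S$ such that every point is within $d_n$-distance $1$ of $D_n$.

Fix a sequence of *weights* $w_j\in\mathbb Q^\times$ in which every nonzero rational occurs infinitely often. Choose $\mu=\mu(n,j)$ so that, for every $q=w_j/w_i$ with $i<j$,
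$$d_\mu(u,u')\le2\ \text{ and }\ d_\mu(v,v')\le2\quad\Longrightarrow\quad d_n(qu+v,\,qu'+v')\le\eta_j.$$

### The class

We consider $\mathbb Q$-vector spaces $A$ with colourings $c_n:A\to D_n$, given by unary predicates, and with the following further structure.

**(B1)** Some vectors are *marked*, each with one label $j<\omega$. The marked vectors are partitioned into *blocks*. A block contains at most one vector with each label.

This is coded by binary relations $E_{ij}(x,z)$, saying that $x,z$ have labels $i,j$ and lie in the same block. If $x$ has label $j$, write $w(x)=w_j$.

An *expression* is an ordered formal sum $\varepsilon=\sum_{s=1}^kq_sx_s$, where the *entries* $x_s$ are distinct marked vectors and $q_s\in\mathbb Q$. Zero coefficients and the empty sum are allowed. Its value in $A$ is $\operatorname{val}(\varepsilon)$. It is *reduced* if
$$\sum_{x_s\in t}q_sw(x_s)\ne0\quad\text{for every block $t$ that contains an entry.}$$
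Its *shape* consists of its coefficients, its labels, and the partition of $\{1,\dots,k\}$ by blocks. Being reduced depends only on the shape. We impose three more conditions.

**(B2)** No nonempty reduced expression has value $0$.

**(B3)** There is a linear map $\chi:A\to S$ such that each error $e_n(x)=d_n(c_n(x),\chi(x))$ is at most $1+2\eta_j$ if $x$ has label $j$, and at most $1$ if $x$ is unmarked.

**(B4)** If $x,z$ lie in one block and have labels $i<j$, then for all $n$, with $q=w_j/w_i$ and $\mu=\mu(n,j)$, the following holds:
$$\Delta_{n,i,j}(x,z):\qquad d_n\big(c_n(z),\ q\,c_\mu(x)+c_\mu(z-qx)\big)\le1+\eta_j.$$

As in Section 3, these conditions define a universal elementary class, and $\chi(x)$ is the uniform limit of the colours $c_n(x)$. Whenever $e_\mu(x)\le 2$ and $e_\mu(z-qx)\le2$, we have

$$e_n(z)\le1\quad\Longrightarrow\quad\Delta_{n,i,j}(x,z)\quad\Longrightarrow\quad e_n(z)\le1+2\eta_j.\tag{6.1}$$

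In this section, a subspace $C$ is *closed* if it contains the entries of every reduced expression with value in $C$. Closedness is transitive, and is preserved by intersections and directed unions. By (B2), $\{0\}$ is closed. A closed subspace contains every block that it meets: consider $1\cdot x+0\cdot z$ with $x,z$ in one block.

**Lemma 6.1.** *Let $C$ be closed, $v$ a vector and $\sigma$ a reduced shape. Only finitely many expressions of shape $\sigma$ have value in $v+C$ and no entry in $C$.*

*Proof.* An expression of shape $\sigma$ is determined by its tuple of blocks. Given infinitely many, pass to an infinite subfamily on which each coordinate of this tuple is constant or injective. Choose two members whose blocks in the nonconstant coordinates are all distinct. Subtract them and cancel the constant coordinates. The result is a nonempty reduced expression with value in $C$ and no entry in $C$, a contradiction. ∎

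In particular, the number $\nu_\sigma(v)$ of expressions of reduced shape $\sigma$ and value $v$ is finite. Add predicates for the existential conditions $\nu_\sigma(v)\ge k$, and let $\mathcal K$ be the resulting class. It is $\forall\exists$-axiomatizable, so it is closed under unions of chains. Since the counts are finite, a subspace of a member of $\mathcal K$, with the induced structure, belongs to $\mathcal K$ exactly when it is closed.

### Verification of (O)

**Lemma 6.2.** *Let $A$ be closed in $B$, and let $F$ be a nonempty finite set of marked vectors outside $A$. There are a block $t$ meeting $F$ and a linear map $\ell:B\to\mathbb Q$ that vanishes on $A\cup(F\setminus t)$ and equals $w$ on $F\cap t$.*

*Proof.* Let $R=\{q\in\mathbb Q^F:\sum_x q_xx\in A\}$. For each block $t$ meeting $F$, put $\phi_t(q)=\sum_{x\in F\cap t}q_xw(x)$. Since $A$ is closed, every $q\in R$ lies in the kernel of some $\phi_t$. A $\mathbb Q$-vector space is not a finite union of proper subspaces, so some $\phi_t$ vanishes on all of $R$. Then $\ell(a+\sum_x q_xx)=\phi_t(q)$, for $a\in A$, is well defined. Extend it linearly to $B$. ∎

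Fix $N<\omega$, and call a marked vector *low* if its label is at most $N$. By (B2), vectors with the same label are linearly independent. So a finite-dimensional subspace has only finitely many low vectors.

Say that a linear map $h$ *respects* $(F,\Gamma)$ if it is injective on $F$ and $c_n(hx)=c_n(x)$ for all $x\in F$ and $n\in\Gamma$.

**Lemma 6.3.** *Let $A$ be closed in $B\in\mathcal K$, let $Z\subseteq B$ be a finite-dimensional subspace, and put $Z_0=Z\cap A$. Let $F\subseteq Z$ and $\Gamma\subseteq\omega$ be finite. There are finite sets $F_0\subseteq Z_0$ and $\Gamma_0\subseteq\omega$ with the following property.*

*Suppose $A'\in\mathcal K$ and $h_0:Z_0\to A'$ is a linear map respecting $(F_0,\Gamma_0)$. Then there are $B'\in\mathcal K$, with $A'$ closed in $B'$, and a linear extension $h:Z\to B'$ of $h_0$ such that:*

1. *$h^{-1}(A')=Z_0$;*
2. *$h$ respects $(F,\Gamma)$;*
3. *$h$ maps the low vectors of $Z\setminus A$ bijectively onto the low vectors of $B'\setminus A'$, preserving their labels and their partition into blocks.*

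*Proof.* We use induction on $\dim(Z/Z_0)$. The case $Z=Z_0$ is trivial. Otherwise, enlarge $F$ so that it contains all low vectors of $Z$ and is not contained in $A$.

If $F\setminus A$ contains marked vectors, apply Lemma 6.2 to the set of them, obtaining $t$ and $\ell$. If it does not, let $t=\emptyset$, and let $\ell$ be any linear functional that vanishes on $A$ but not on all of $F$. Put $Z^-=Z\cap\ker\ell$. In both cases, the marked vectors of $F\setminus Z^-$ are exactly those of $F\cap t$.

Enumerate $F\setminus Z^-$ as $x_1,\dots,x_k$, and assign labels $j_1<\dots<j_k$ with $w_{j_l}=\ell(x_l)$. The marked vectors come first, with their own labels. The unmarked vectors receive new labels greater than $N$. This is possible because every weight occurs infinitely often. By (B3), (B4) and (6.1), the following hold in $B$ for all $n$:

$$e_n(x_1)\le1+2\eta_{j_1},\qquad\Delta_{n,j_m,j_l}(x_m,x_l)\quad(m<l).\tag{6.2}$$

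For $m<l$, the vector $u_{ml}=x_l-(w_{j_l}/w_{j_m})x_m$ lies in $Z^-$. Put
$$F^-=(F\cap Z^-)\cup\{0\}\cup\{u_{ml}:m<l\},$$
and define $\Gamma_k\subseteq\dots\subseteq\Gamma_1$ by (3.5). Let $F_0,\Gamma_0$ be given by the inductive hypothesis for $Z^-,F^-,\Gamma_1$.

Given $A'$ and $h_0$, the inductive hypothesis supplies $B^-$ and $h:Z^-\to B^-$. Let $B'=B^-\oplus\mathbb Qx_1'$. Extend $h$ by $h(x_1)=x_1'$, and extend $\chi$ by $\chi(x_1')=\chi(x_1)$. Put $x_l'=h(x_l)$.

The map $h$ is injective on $F$. Indeed, it is injective on $F\cap Z^-$, and it separates vectors with different values of $\ell$. If $\ell(x_m)=\ell(x_l)$ with $m<l$, then $x_l'-x_m'=h(u_{ml})\ne0$.

Make $\{x_1',\dots,x_k'\}$ a new block, with labels $j_1,\dots,j_k$, and mark no other new vector. Copy $c_n(x_l')=c_n(x_l)$ for $n\in\Gamma_l$, and choose all other new colours accurately.

The three checks of Lemma 3.2 apply. Copied colours satisfy (B4) by (6.2), because the required colours of $x_m$ and $u_{ml}$ are preserved. They satisfy (B3) by (6.2) when $l=1$, and by the second implication of (6.1), with $x=x_1'$, when $l>1$. All errors are then at most $2$, so the accurate colours satisfy (B4) by the first implication of (6.1).

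There is a linear functional on $B'$, with kernel $B^-$, that sends each $x_l'$ to $w_{j_l}$. It is nonzero on the value of any reduced expression involving the new block. Hence (B2) holds, and $B^-$ is closed in $B'$.

Properties (1) and (2) hold by construction. For (3), the new low vectors are exactly the images of the low vectors of $Z\setminus Z^-$. The latter all lie in $t$. Moreover, $t$ contains no low vector of $Z^-$, since all such vectors lie in $F$. So (3) follows from the inductive hypothesis. ∎

**Proposition 6.4.** *$\mathcal K$ satisfies (O).*

*Proof.* Let $A$ be closed in $B$, and let $B\models\varphi(\bar a,\bar b)$. Let $F$ consist of $\bar a$, $\bar b$ and the values of the terms in $\varphi$. Let $\Gamma$ and $\Sigma$ be the sets of colour indices and shapes in $\varphi$. Let $N$ bound all labels in $\varphi$ and $\Sigma$.

Let $Z$ be spanned by $F$ and the entries of all expressions with shape in $\Sigma$ and value in $F$. It is finite-dimensional by Lemma 6.1. Put $Z_0=Z\cap A$, and let $W$ be the finite set of low vectors of $Z\setminus A$.

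Let $v\in F$ and $\sigma\in\Sigma$. Sorting expressions by their entries outside $A$ gives

$$\nu^B_\sigma(v)=\sum_I\sum_\varepsilon\nu^A_{\sigma|I^c}\big(v-\operatorname{val}(\varepsilon)\big).\tag{6.3}$$

Here $I$ ranges over the unions of parts of the partition in $\sigma$. The inner sum is over expressions $\varepsilon$ of the restricted shape $\sigma|I$, with entries in $W$, such that $v-\operatorname{val}(\varepsilon)\in Z_0$. Both sums are finite.

Take $F_0,\Gamma_0$ from Lemma 6.3. Let $\theta(\bar x)$ say that there is a linear map $h_0$ on $Z_0$, sending $\bar a$ to $\bar x$, that

- respects $(F_0,\Gamma_0)$;
- preserves the truth values of $E_{ij}$ on $F\cap A$, for $i,j\le N$;
- preserves each of the finitely many numbers on the right of (6.3).

Quantifying over the image of a basis of $Z_0$, we see that $\theta$ is existential. It holds of $\bar a$ in $A$.

Suppose $A'\models\theta(\bar a')$, and take $B'$ and $h$ from Lemma 6.3. By (1) and (3), the count $\nu^{B'}_\sigma(hv)$ is given by the same sum as (6.3), with $h$ applied throughout. So $h$ preserves $\nu_\sigma$ on $F$ for $\sigma\in\Sigma$.

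The map $h$ also preserves the truth values of $E_{ij}$ on $F$ for $i,j\le N$. For pairs inside $A$, this is part of $\theta$. For pairs outside $A$, it follows from (3). For mixed pairs, the relation fails on both sides by closedness. Finally, (2) handles equalities and colours. Thus $B'\models\varphi(\bar a',h\bar b)$. ∎

Let $T$ be a theory given by Lemma 2.1, and let $V$ be its monster model.

### Simplicity

Write $\operatorname{cl}(X)$ for the smallest closed subspace containing $X$. By Lemma 6.1 it has size at most $|X|+\aleph_0$. For closed $C\subseteq A,B$, define $A\downarrow_CB$ to mean:

> $A\cap B=C$, and every reduced expression with value in $A+B$ has all its entries in $A\cup B$.

The second condition says that $A+B$ is closed and has no marked vectors outside $A\cup B$. For arbitrary sets, $X\downarrow_ZY$ means $\operatorname{cl}(XZ)\downarrow_{\operatorname{cl}(Z)}\operatorname{cl}(YZ)$.

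**Proposition 6.5.** *$T$ is simple, and $\downarrow$ is forking independence.*

*Proof.* We check Fact 2.2. Invariance and symmetry are clear.

*Transitivity.* Let $C\subseteq A$ and $C\subseteq B_0\subseteq B$ be closed. Suppose $A\downarrow_CB$, and take a reduced expression with value $a+b_0$, where $a\in A$ and $b_0\in B_0$. Its entries outside $A$ form a reduced expression $\varepsilon$ with entries in $B$. Then $\operatorname{val}(\varepsilon)-b_0\in A\cap B=C$. So $\operatorname{val}(\varepsilon)\in B_0$, and the entries of $\varepsilon$ lie in $B_0$. Thus $A\downarrow_CB_0$, and $\operatorname{cl}(AB_0)=A+B_0$. Since $(A+B_0)\cap B=B_0$, we also have $A+B_0\downarrow_{B_0}B$.

Conversely, these two independences give $A\cap B=A\cap B_0=C$. They also show that $A+B$ is closed, and that its marked vectors lie in $(A+B_0)\cup B$, hence in $A\cup B$.

*Finite character.* This follows from transitivity, because $\operatorname{cl}(ZY)$ is the directed union of the sets $\operatorname{cl}(ZY_0)$ for finite $Y_0\subseteq Y$.

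*Local character.* Let $X$ be finite and $B=\operatorname{cl}(Y)$. By Lemma 6.1 and a countable iteration, there is a countable closed $A\supseteq X$ with the following property: every reduced expression with value in $A+B$ and no entry in $B$ has its entries in $A$. Then $A\downarrow_{A\cap B}B$. Choose a countable $Z\subseteq Y$ with $A\cap B\subseteq\operatorname{cl}(Z)$. Symmetry and transitivity give $X\downarrow_ZY$.

*Extension.* Let finitely many $A_s\in\mathcal K$ have a common closed subspace $C$. Form their direct sum $U$ over $C$, so that $U/C=\bigoplus_sA_s/C$. Give it only the marks and blocks of the $A_s$, and extend $\chi$ linearly.

If a reduced expression has an entry in $A_s\setminus C$, then its value has nonzero component in $A_s/C$, because $C$ is closed in $A_s$. Hence $C$ and all partial sums of the $A_s$ are closed in $U$, and (B2) holds. Any colouring that extends those of the $A_s$ and is accurate elsewhere makes $U$ a member of $\mathcal K$. With two summands, Lemma 2.1 now gives extension.

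*The independence theorem.* Pass to closures, so that $A_i\downarrow_MB_i$, $B_1\downarrow_MB_2$, and $A_1\cong A_2$ over $M$. Form $U$ from $B_1$, $B_2$ and a copy $A$ of $A_1$, over $M$. Colour $A+B_i$ as $A_i+B_i$ is coloured, and keep the given colours on $B_1+B_2$.

These three subspaces intersect pairwise in $A$, $B_1$ and $B_2$, so the colourings are compatible. By independence and (B3), they are accurate outside $A\cup B_1\cup B_2$. Colour the rest of $U$ accurately, and embed $U$ in $V$ over $B_1+B_2$. The image of $A$ is independent from $B_1+B_2$ over $M$. It has the required types by Lemma 2.1(2). ∎

### The connected components

The subgroup $H=\ker\chi$ is type-definable over $\emptyset$, since $\chi$ is the uniform limit of the $c_n$. For every $s\in S$, an unmarked, accurately coloured line $\mathbb Qv$ with $\chi(v)=s$ embeds in $V$ over $\{0\}$. So $V/H\cong S$. Thus $H$ has bounded index, and $V^{00}_A\subseteq H$ for every small $A$.

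For the reverse inclusion, let $a\in H$, and let $M\supseteq A$ be a small model. Extend $\operatorname{cl}(Ma)$ by a new basis vector $b$, with $\chi(b)=0$ and no new marks. Give each new vector accurate colours that depend only on its value under $\chi$. Embed this extension in $V$.

The subspaces $M+\mathbb Qb$ and $M+\mathbb Q(b-a)$ are closed, and $b\mapsto b-a$ defines an isomorphism between them over $M$. Hence $b\equiv_Mb-a$. Elements with the same type over $M$ lie in the same coset of $V^{00}_A$, so $a\in V^{00}_A$. Therefore $V^{00}_A=H$.

Finally, $V$ is divisible, so it has no proper subgroup of finite index. Thus $V^0_A=V$. A definable subgroup containing $H$ has bounded, hence finite, index, and so equals $V$. Since $H\neq V$, the subgroup $H$ is not an intersection of definable subgroups. This proves Theorem C. ∎
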